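\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{que}{Question}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\crit}{crit}

\title[Universality of the phase transition]{Universality of the phase transition for products of random matrices with independent entries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Products of random matrices, Lyapunov exponents, universality, Tracy--Widom distribution, local law}

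\begin{document}

\begin{abstract}
Liu, Wang and Wang showed that the largest singular value of a product of $M$ complex Ginibre matrices of size $N$ has Gaussian, critical or Tracy--Widom fluctuations according as $M/N$ tends to $\infty$, to $\gamma\in(0,\infty)$ or to $0$. They asked whether this remains true for non-Gaussian entries. We prove that it does, for independent entries with bounded moments, of which only the first two need match the Gaussian ones. The critical and Tracy--Widom limits hold throughout their regimes. The Gaussian limit is proved for $M\le N^{4-\delta}$, and its centering acquires a fourth-cumulant correction that matters once $M$ is of order $N^3$. The sine process is obtained for $N^\delta\le M=o(N)$. For real entries we prove the Gaussian limit, and we show that the critical limit exists and is universal. The main tool is an entrywise local law that is uniform in the number of factors.
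\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Lyapunov exponents}

The growth of solutions of a random linear recursion $v(t)=X_tv(t-1)$ in dimension $N$ is governed by the singular values of
\begin{equation}\label{product}
\Pi_M=X_M\cdots X_2X_1 .
\end{equation}
Let $\xi_1\ge\dots\ge\xi_N\ge-\infty$ be the logarithms of the eigenvalues of $\Pi_M^*\Pi_M$. For i.i.d.\ factors and fixed $N$, the theorems of Furstenberg and Kesten \cite{FK} and Oseledets \cite{Os} show, under a logarithmic moment condition, that $\xi_k/(2M)$ converges almost surely. The limit is the $k$-th Lyapunov exponent. It depends on the law of the factors and can rarely be computed. For Ginibre factors, whose entries are independent standard real ($\beta=1$) or complex ($\beta=2$) Gaussians, Newman \cite{Newman} and Forrester \cite{Forrester} found the value
\[
\frac12\Big(\log\frac2\beta+\psi\Big(\frac\beta2(N-k+1)\Big)\Big),
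\]
where $\psi$ is the digamma function. For large $N$ the top $\xi_k$ are thus spaced about $M/N$ apart, and each fluctuates by about $\sqrt{M/N}$. This leads to three regimes:
\[
\text{I) } M/N\to\infty,\qquad \text{II) } M/N\to\gamma\in(0,\infty),\qquad \text{III) } M/N\to0 .
\]

\subsection{Universality}

For complex Ginibre factors the $\xi_k$ form a determinantal process. From its kernel, Liu, Wang and Wang \cite{LWW} derived Gaussian fluctuations in case I, a critical kernel in case II, and the Airy and sine kernels in case III. The critical kernel was found independently by Akemann, Burda and Kieburg \cite{ABK19}. Question 4 of \cite{LWW} asks for these three theorems when the entries are i.i.d.\ and satisfy only moment conditions. Universality is also conjectured in \cite{ABK20}.

The rigorous extensions known to us require invariance of the factors. Ahn \cite{Ahn} proved universality in case II for right unitarily invariant complex matrices, and Gu and Liu \cite{GL} treated truncated unitary matrices. Hanin and Paouris \cite{HP} proved normality for real Ginibre factors when $M/N$ exceeds a power of $\log N$, and conjectured their result for more general entries. In case II the real problem is listed as open in \cite{HH}, even for Gaussian entries.

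Without invariance, Hanin and Nica \cite{HN} found the fluctuations of $\log\|\Pi_Mv\|$ for a fixed vector $v$. Hanin and Jiang \cite{HJ} proved universality of the global distribution of singular values as $M,N\to\infty$, and left local universality open. Local universality is known for a single factor with a general population matrix \cite{KY}, and in the bulk for fixed noncomposite polynomials in Wigner matrices \cite{GHW}. Neither result allows the number of factors to grow. Our purpose is to establish local universality for a growing number of factors with general independent entries.

\subsection{Main results}

Fix $\beta\in\{1,2\}$. Throughout, the $MN^2$ entries $x$ of $X_1,\dots,X_M$ are independent, real if $\beta=1$ and complex if $\beta=2$, and satisfy
\begin{equation}\label{assume}
\E x=0,\qquad \E|x|^2=1,\qquad \E x^2=0\ \text{ if }\beta=2,\qquad \E|x|^p\le C_p\ \text{ for all }p,
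\end{equation}
with constants $C_p$ independent of $M$ and $N$. The entries need not be identically distributed, symmetric or continuous. All limits are taken as $N\to\infty$ with $M=M(N)$.

\begin{thm}[Normality in case I]\label{thm:I}
Let $\beta\in\{1,2\}$. Suppose that $M/N\to\infty$, that $M\le N^{4-\delta}$ for some $\delta>0$, and that all entries have the same fourth cumulant $\kappa=\E|x|^4-1-2/\beta$. Put
\begin{equation}\label{centering}
\ell_j=(M+1)\Big(\log\frac2\beta+\psi\Big(\frac\beta2(N-j+1)\Big)\Big)-\kappa\Big(2j-1+\frac2\beta\Big)\frac{M}{2N^2}.
\end{equation}
For fixed $k$, the variables $\sqrt{\beta N/(2M)}\,(\xi_j-\ell_j)$, $1\le j\le k$, converge jointly in distribution to independent standard Gaussians.
\end{thm}

For case II, recall from \cite{LWW} the kernel
\[
K_{\crit}(x,y;\gamma)=\int_{1-i\infty}^{1+i\infty}\frac{ds}{2\pi i}\oint\frac{dt}{2\pi i}\,\frac1{s-t}\frac{\Gamma(t)}{\Gamma(s)}\frac{e^{\gamma s^2/2-ys}}{e^{\gamma t^2/2-xt}} .
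\]
Here the $t$-contour lies in $\Re t<1$, begins and ends at $-\infty$, and winds positively around $0,-1,-2,\dots$. Let $F_{\crit}(x;\gamma)=\det(I-K_{\crit})_{L^2(x,\infty)}$. To cover both values of $\beta$ we also use the diffusion on $l\times l$ positive definite matrices given by the It\^o equation
\begin{equation}\label{sde}
d\Sigma^{(l)}=(\Sigma^{(l)})^{1/2}\,dH\,(\Sigma^{(l)})^{1/2},\qquad \Sigma^{(l)}(0)=I.
\end{equation}
The driving process $H$ is a real symmetric ($\beta=1$) or Hermitian ($\beta=2$) Brownian motion, with variance $1$ off the diagonal and $2/\beta$ on it, per unit time.

\begin{thm}[Criticality in case II]\label{thm:II}
Let $\beta\in\{1,2\}$ and $M/N\to\gamma\in(0,\infty)$. Put $\chi_j=\xi_j-(M+1)(\log N-\frac1{2N})$.
\begin{enumerate}
\item As $l\to\infty$, the decreasingly ordered eigenvalues of $l^{-1}\Sigma^{(l)}(\gamma)$ converge in finite-dimensional distributions to almost surely positive variables $\alpha_1\ge\alpha_2\ge\cdots$. For every fixed $k$,
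\[
(\chi_j)_{j\le k}\ \longrightarrow\ (\log\alpha_j+\gamma/2)_{j\le k}\quad\text{in distribution.}
\]
In particular the limit depends only on $\beta$ and $\gamma$.
\item If $\beta=2$, then $\sum_j\delta_{\chi_j}$ converges in distribution to the determinantal process with kernel $K_{\crit}$, and $\Prob(\chi_1\le x)\to F_{\crit}(x;\gamma)$ for every $x$.
\end{enumerate}
\end{thm}

Convergence of point processes always refers to the vague topology. For case III we use the parametrization of \cite{LWW}. Fix $\theta\in[0,\pi)$, let $\varphi=\theta/(M+1)$, and set
\begin{equation}\label{Erho}
\begin{aligned}
E&=\frac{\sin^{M+1}\theta}{\sin^M(M\varphi)\,\sin\varphi},&\qquad \rho&=\frac{N\sin\theta\,\sin\varphi}{\pi\sin (M\varphi)}&\qquad&\text{if }\theta>0,\\
E&=\frac{(M+1)^{M+1}}{M^M},& \rho&=2^{1/3}\Big(\frac N{M+1}\Big)^{2/3}&&\text{if }\theta=0 .
\end{aligned}
\end{equation}
The rescaled points are $x_j=\rho\,(\xi_j-M\log N-\log E)$.

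\begin{thm}[GUE statistics in case III]\label{thm:III}
Let $\beta=2$, $M\to\infty$ and $M/N\to0$.
\begin{enumerate}
\item If $\theta=0$, then $\sum_j\delta_{x_j}$ converges in distribution to the Airy point process, and $x_1$ converges in distribution to the GUE Tracy--Widom law $F_{\mathrm{GUE}}$.
\item If $\theta\in(0,\pi)$ and $M\ge N^\delta$ for some $\delta>0$, then $\sum_j\delta_{x_j}$ converges in distribution to the determinantal process with kernel $\frac{\sin\pi(x-y)}{\pi(x-y)}$.
\end{enumerate}
\end{thm}

Theorems \ref{thm:II} and \ref{thm:III} rest on the following estimate, which covers every number of factors from $1$ to a multiple of $N$.

\begin{thm}[Comparison with Ginibre products]\label{thm:comp}
Let $\beta\in\{1,2\}$, and fix $\theta\in[0,\pi)$ and $C_0,\epsilon>0$. Let $f_1,\dots,f_q:\mathbb R\to\mathbb R$ be smooth, vanish near $-\infty$, and have compactly supported derivatives. Let $\Phi:\mathbb R^q\to\mathbb R$ be smooth and bounded, with bounded derivatives of all orders. Put $\mathbf S=(\sum_jf_1(x_j),\dots,\sum_jf_q(x_j))$, and let $\mathbf S^{\mathrm{Gin}}$ be the same vector for Ginibre factors with the same $\beta$. Then, uniformly in $1\le M\le C_0N$,
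\[
\big|\E\Phi(\mathbf S)-\E\Phi(\mathbf S^{\mathrm{Gin}})\big|\le CN^\epsilon\frac\rho N\asymp N^\epsilon\times
\begin{cases}N^{-1/3}M^{-2/3},&\theta=0,\\ M^{-1},&\theta\in(0,\pi).\end{cases}
\]
\end{thm}

\begin{rem}
Theorems \ref{thm:I}--\ref{thm:III} answer Question 4 of \cite{LWW} except in two ranges. They do not cover case I for $M$ beyond $N^{4-\delta}$, or the sine kernel for $M$ smaller than every power of $N$. In case I the Ginibre statement cannot extend unchanged to all $M$: by \eqref{centering} it fails at $M\asymp N^3$ when $\kappa\neq0$. For real entries in case III, Theorem \ref{thm:comp} reduces the problem to real Ginibre products, whose limit we do not identify.
\end{rem}

\begin{rem}
To prove Theorem \ref{thm:comp} we replace the rows of the leftmost factor by Gaussian rows, move the resulting Ginibre matrix to the right end of the product, and repeat. The row being replaced then enters only through quadratic forms in a resolvent. All entries of this resolvent are $\bigO(N^\epsilon/M)$, and this gain pays for the $MN$ replacements.

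Several ingredients are borrowed. Moving the Ginibre factor is an instance of the weak commutation relation of Ipsen and Kieburg \cite{IK}. Lindeberg replacement for local statistics goes back to Tao and Vu \cite{TV}; see \cite{EY} for its resolvent form and \cite{PY} for the replacement of whole columns. We prove the resolvent bound by revealing one row at a time along a random characteristic, an idea used for Wigner matrices by von Soosten and Warzel \cite{vSW}. Theorem \ref{thm:I} uses moving frames, as in \cite{Newman,HP,HJ}. Equation \eqref{sde} is the linear case of the covariance equation of Li, Nica and Roy \cite{LNR}. Recovering the top eigenvalues from Gram matrices of fixed size follows Olshanski and Vershik \cite{OV}. For $\beta=2$, the description of the critical limit by Brownian motion on the general linear group is due to Ahn \cite{Ahn}; see also \cite{AM}.
\end{rem}

Section \ref{sec:proofs} contains the proofs. Section \ref{sec:disc} comments on the centering in case I and lists open questions.

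\section{Proofs of main theorems}\label{sec:proofs}

Write $Y_t=N^{-1/2}X_t$, $R_t=Y_t\cdots Y_1$ and $R_0=I$. Let $\lambda_1\ge\dots\ge\lambda_N$ be the eigenvalues of $R_M^*R_M$, so that $\xi_j=M\log N+\log\lambda_j$ and $x_j=\rho\log(\lambda_j/E)$. We use the operator norm $\|\cdot\|$, the Hilbert--Schmidt norm $\|\cdot\|_{\HS}$, and $\|A\|_{\max}=\max_{j,l}|A_{jl}|$. For a matrix, $\Im A=(A-A^*)/(2i)$.

Constants may depend on the fixed parameters and on the $C_p$ in \eqref{assume}, but not on $M$ or $N$, and $N$ is assumed large. An event holds \emph{with overwhelming probability} if its complement has probability $\bigO(N^{-p})$ for every $p$, uniformly in the indices involved. This property survives intersections of polynomially many events.

We use two standard inequalities, valid for $p\ge2$. If $y^*$ and $\tilde y^*$ are distinct rows of some $Y_t$ and $A$ is deterministic, then \cite[Lemma B.26]{BS}
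\begin{equation}\label{quad}
\|y^*Ay-N^{-1}\tr A\|_{L^p}+\|y^*A\tilde y\|_{L^p}\le C(p)N^{-1}\|A\|_{\HS}.
\end{equation}
For martingale differences $d_i$, Burkholder's inequality gives
\begin{equation}\label{burk}
\Big\|\sum_i d_i\Big\|_{L^p}\le C(p)\Big(\sum_i\|d_i\|_{L^p}^2\Big)^{1/2}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:I}}

Let $V$ be an $N\times(k+1)$ matrix of standard real or complex Gaussians, according to $\beta$, independent of the factors. For $l\le k+1$ let $\Delta_l$ be the leading $l\times l$ minor of $V^*R_M^*R_MV$, with $\Delta_0=1$. We first prove a central limit theorem for these minors and then pass to the eigenvalues. In this proof $\tO(N^{-a})$ denotes a quantity that, for each $\epsilon>0$, is at most $N^{\epsilon-a}$ in norm with overwhelming probability.

\smallskip\noindent\emph{Step 1: moving frames.}
Put $Z_0=N^{-1/2}V$. Let $U_t$ be the Gram--Schmidt orthonormalization of the columns of $Z_t$, or a fixed isometry if they are dependent, and put $Z_{t+1}=Y_{t+1}U_t$. Let $W_t=Z_t^*Z_t$. A superscript $[l]$ denotes restriction to the first $l$ coordinates, and $\E'$ denotes expectation conditional on everything before time $t$.

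Under $\E'$ the rows $p_i^*$ of $\sqrt NZ_t$ are independent and centered. They have the second moments of a standard Gaussian vector, and bounded moments of all orders by \eqref{burk}. Hence $W_t=I+\tO(N^{-1/2})$, and every row of $U_t$ is $\tO(N^{-1/2})$. The Gram--Schmidt matrices are triangular, so with overwhelming probability
\begin{equation}\label{minors}
\Delta_l=N^l\prod_{t=0}^M\det W_t^{[l]} .
\end{equation}

Let $t\ge1$, and let $u_j^*$ be the rows of $U_{t-1}$. The conditional cumulants of $p_i$ of order $r\ge3$ are bounded by $C\sum_j|u_j|^r=\tO(N^{-1/2})$. Thus every conditional moment of $p_i$ equals its Gaussian value up to $\tO(N^{-1/2})$. For the fourth moment, direct expansion gives
\[
\E'|p_i^{[l]}|^4=l(l+2/\beta)+\kappa\sum_j|u_j^{[l]}|^4 .
\]
The vectors $u_j^{[l]}$ are obtained from the corresponding rows of $Z_{t-1}$ by applying a matrix $I+\tO(N^{-1/2})$. Applying \eqref{burk} to the fourth powers of the norms of those conditionally independent rows, we get
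\begin{equation}\label{l4}
\sum_j|u_j^{[l]}|^4=\frac{l(l+2/\beta)}N+\tO(N^{-3/2}).
\end{equation}

\smallskip\noindent\emph{Step 2: the central limit theorem.}
Let $H_t=W_t^{[l]}-I=N^{-1}\sum_i(p_i^{[l]}p_i^{[l]*}-I)$. Then
\[
\log\det W_t^{[l]}=P(H_t)+\tO(N^{-5/2}),\qquad P(H)=\sum_{r=1}^4\frac{(-1)^{r-1}}r\tr H^r .
\]
We compare $\E'P(H_t)$ with its value for Gaussian $p_i$. The term $r=1$ vanishes. Since $\E'\tr H_t^2=N^{-2}\sum_i(\E'|p_i^{[l]}|^4-l)$, by \eqref{l4} this expectation exceeds its Gaussian value by $\kappa l(l+2/\beta)N^{-2}+\tO(N^{-5/2})$. For $r=3,4$, the expectation $\E'\tr H_t^r$ is $N^{-r}$ times a sum of $\bigO(N^{r-2})$ products of moments. It therefore equals its Gaussian value up to $\tO(N^{-5/2})$.

In the Gaussian case, $(\beta N/2)^l\det W_t^{[l]}$ is a product of independent Gamma variables with shapes $\beta(N-j+1)/2$, $j\le l$. Both $\log\det W_t^{[l]}$ and $P(H_t)$ are then bounded in $L^2$, so their means differ by $\bigO(N^{\epsilon-5/2})$. It follows that in general
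\[
\E'P(H_t)=\sum_{j=1}^l\Big(\psi\Big(\frac\beta2(N-j+1)\Big)-\log\frac{\beta N}2\Big)-\frac{\kappa\, l(l+2/\beta)}{2N^2}+\tO(N^{-5/2}).
\]
The errors add up to $M\,\tO(N^{-5/2})$, which is $o(\sqrt{M/N})$ because $M\le N^{4-\delta}$.

In the martingale $\sum_t(P(H_t)-\E'P(H_t))$, the terms $r\ge2$ have total variance $\bigO(M/N^2)$ and are negligible. The term $r=1$ is the sum over $t$ and $j\le l$ of the martingale differences $(W_t)_{jj}-1$. These have conditional covariances $\frac2{\beta N}\delta_{jj'}+\tO(N^{-3/2})$ and fourth moments $\bigO(N^{-2})$. Note also that $\log N=\log\frac2\beta+\psi(\frac\beta2(N-j+1))+o(1)$. By \eqref{minors} and the martingale central limit theorem,
\begin{equation}\label{cltminors}
\sqrt{\frac{\beta N}{2M}}\Big(\log\frac{\Delta_j}{\Delta_{j-1}}-\ell_j\Big)_{j\le k+1}\longrightarrow\mathcal N(0,I)\quad\text{in distribution.}
\end{equation}

\smallskip\noindent\emph{Step 3: from minors to eigenvalues.}
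Let $e_l$ be the $l$-th elementary symmetric polynomial in the $\lambda_i$. Condition on $R_M$. By the invariance of $V$ and the Cauchy--Binet formula, $\Delta_l/e_l$ is a convex combination of variables distributed as $|\det G|^2$, where $G$ is an $l\times l$ Ginibre matrix. Both $\E|\det G|^2$ and $\E|\det G|^{-1/2}$ are finite, so Jensen's inequality shows that $\log(\Delta_l/e_l)$ is tight.

Put $\tau_l=\sum_{i\ge l}\lambda_i$. Removing the largest index from each monomial gives $e_l\le e_{l-1}\tau_l$. In the other direction,
\[
le_l=\sum_{|S|=l-1}\Big(\prod_{i\in S}\lambda_i\Big)\sum_{i\notin S}\lambda_i\ge e_{l-1}\tau_l .
\]
Hence \eqref{cltminors} holds with $\tau_j$ in place of $\Delta_j/\Delta_{j-1}$. Since $\ell_j-\ell_{j+1}\sim M/N\gg\sqrt{M/N}$, we have $\tau_{j+1}/\tau_j\to0$ in probability for $j\le k$. Thus $\lambda_j/\tau_j\to1$ in probability, and the theorem follows. \qed

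\subsection{Proofs of Theorems \ref{thm:II} and \ref{thm:III}}

Here we assume Theorem \ref{thm:comp}, which is proved in Section \ref{sec:comp}. We also use the following result.

\begin{thmA}[{\cite[Theorems 1.2 and 1.3]{LWW}}]
Let the factors be complex Ginibre matrices, so that the $\xi_j$ form a determinantal process.
\begin{enumerate}
\item If $M/N\to\gamma\in(0,\infty)$, the kernel of $(\chi_j)$ converges locally uniformly to $K_{\crit}$, and $\Prob(\chi_1\le x)\to F_{\crit}(x;\gamma)$, a continuous function of $x$.
\item If $M\to\infty$ and $M/N\to0$, a conjugate of the kernel of $(x_j)$ converges locally uniformly, to the sine kernel for $\theta\in(0,\pi)$ and to the Airy kernel for $\theta=0$. For $\theta=0$ also $\Prob(x_1\le x)\to F_{\mathrm{GUE}}(x)$.
\end{enumerate}
\end{thmA}

Locally uniform convergence of kernels implies convergence in distribution of the determinantal processes.

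Under the hypotheses of Theorem \ref{thm:II} (with $\theta=0$) or of Theorem \ref{thm:III}, the bound in Theorem \ref{thm:comp} tends to $0$ for small $\epsilon$. Take $f\ge0$ smooth with compact support, and $\Phi(s)=e^{-s}$ for $s\ge0$. This transfers the convergence of Laplace functionals, and hence of point processes, from Ginibre factors to general ones.

For the largest points, fix $b_1,\dots,b_k\in\mathbb R$ and $\sigma>0$. Choose smooth $f_j$ with $\mathbf 1_{[b_j+\sigma,\infty)}\le f_j\le\mathbf 1_{(b_j,\infty)}$. Let $\Phi(s)=\prod_j\Phi_j(s_j)$, where $\Phi_j$ decreases smoothly from $1$ on $(-\infty,j-1]$ to $0$ on $[j,\infty)$. Then
\[
\mathbf 1\{x_j\le b_j\text{ for all }j\le k\}\le\Phi(\mathbf S)\le\mathbf 1\{x_j\le b_j+\sigma\text{ for all }j\le k\}.
\]
So convergence in distribution of $(x_1,\dots,x_k)$ also transfers. In case II, $\chi_j$ is an affine function of $x_j$ with convergent coefficients, since $\rho\to2^{1/3}\gamma^{-2/3}$ and $E/N\to e\gamma$. With Theorem A, this proves Theorem \ref{thm:III} and part (2) of Theorem \ref{thm:II}. It also reduces part (1) to Ginibre factors.

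\begin{proof}[Proof of part (1) of Theorem \ref{thm:II} for Ginibre factors]
Put $\alpha_j^N=\lambda_j/N$ and $\tau^N=\sum_j\alpha_j^N$. Then $\chi_j=\log\alpha_j^N+\gamma/2+o(1)$. Since $\E\tau^N=1$, the family $(\tau^N,\alpha_1^N,\alpha_2^N,\dots)$ is tight in the product topology. Let $(\tau,\alpha_1,\alpha_2,\dots)$ be a subsequential limit. By Fatou's lemma, $\sum_j\alpha_j\le\tau$.

Fix $l$, and let $g_1,g_2,\dots$ be independent standard Gaussian vectors of dimension $l$, independent of the rest. We have $\sum_{j>n}(\alpha_j^N)^2\le(\tau^N)^2/n$, which controls the conditional variance of the tail of the second sum below. Hence, in distribution along the subsequence,
\begin{equation}\label{gram}
\sum_j\alpha_j^Ng_jg_j^*=\tau^NI+\sum_j\alpha_j^N(g_jg_j^*-I)\ \longrightarrow\ \Sigma:=\Big(\tau-\sum_j\alpha_j\Big)I+\sum_j\alpha_jg_jg_j^* .
\end{equation}

The left side has the law of $\Sigma_M$, where $\Sigma_t=N^{-1}V^*R_t^*R_tV$ and $V$ is an independent $N\times l$ Gaussian matrix. By invariance, $\Sigma_t=\Sigma_{t-1}^{1/2}W_t\Sigma_{t-1}^{1/2}$, where the $W_t$ are independent copies of $N^{-1}V^*V$. The matrix $W_t-I$ is centered, has the covariance of $H(1/N)$, and has fourth moments $\bigO(N^{-2})$. Also $\Sigma_0\to I$ in probability.

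Equation \eqref{sde} has smooth, nondegenerate coefficients on the open positive definite cone. Its solution never leaves the cone or explodes, because $\log\det\Sigma^{(l)}$ is a Brownian motion with constant drift and $\tr\Sigma^{(l)}$ is a positive local martingale. The convergence theorem for Markov chains \cite[Theorem 11.2.3]{SV}, localized to compact subsets of the cone, now shows that $\Sigma$ has the law of $\Sigma^{(l)}(\gamma)$. By ellipticity this law has a density.

Now let $l\to\infty$ in the formula for $\Sigma$. The $n$ largest eigenvalues of $l^{-1}\sum_{j\le n}\alpha_jg_jg_j^*$ tend to $\alpha_1,\dots,\alpha_n$ by the law of large numbers. The norm of the rest of $l^{-1}\Sigma$ has conditional mean at most $\tau/l+\sum_{j>n}\alpha_j$. So the $j$-th largest eigenvalue of $l^{-1}\Sigma$ tends to $\alpha_j$ in probability. This gives the stated description of $(\alpha_j)$, and shows that its law does not depend on the subsequence.

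Finally, if $\alpha_k=0$, then for $l=k+1$ the matrix $\Sigma$ in \eqref{gram} has a repeated eigenvalue. This has probability zero because $\Sigma$ has a density.
\end{proof}

\subsection{Proof of Theorem \ref{thm:comp}}\label{sec:comp}

From now on $1\le M\le C_0N$. By \eqref{Erho}, $E\asymp M$ and $1/C\le\rho\le CN/M$. We need two lemmas, whose proofs are postponed to Sections \ref{sec:crude} and \ref{sec:local}.

\begin{lem}\label{lem:crude}
Fix $\sigma>0$. With overwhelming probability, for all $0\le t\le M$,
\[
\|R_t\|^2\le N^\sigma M\qquad\text{and}\qquad\max_j\,(R_tR_t^*)_{jj}\le N^\sigma .
\]
\end{lem}

\begin{lem}[Entrywise local law]\label{lem:local}
Fix $\epsilon\in(0,\frac1{10})$ and $C_1>0$, and let
\[
\mathcal D=\{z:|z-E|\le C_1E/\rho,\ |\Im z|\ge N^{-\epsilon}E/\rho\}.
\]
Let $y_1^*,\dots,y_N^*$ be the rows of $Y_M$, and put
\[
W=R_{M-1}^*\Big(\sum_{i<N}y_iy_i^*\Big)R_{M-1},\qquad Q(z)=R_{M-1}(z-W)^{-1}R_{M-1}^* .
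\]
There is a deterministic number $b$, with $|b|\le C/M$ and $\Re(1-b)\ge1/C$, such that with overwhelming probability
\[
\sup_{z\in\mathcal D}\|Q(z)-bI\|_{\max}\le\Lambda:=N^{4\epsilon}\rho/N .
\]
\end{lem}

\subsubsection{Replacement of rows}

Since $\epsilon$ is arbitrary, it suffices to prove the theorem with $N^{8\epsilon}$ in place of $N^\epsilon$. We may assume $\rho/N\le N^{-6\epsilon}$, as otherwise this bound is trivial. Then $N^\epsilon\Lambda\le N^{-\epsilon}$.

\smallskip\noindent\emph{Step 1: reduction to one row of the leftmost factor.}
If $G$ is a Ginibre matrix and $B$ is a deterministic square matrix over the same field, the singular values of $GB$ and $BG$ have the same law. Indeed, by invariance we may take $B$ real and diagonal, and then $BG=(G^*B)^*$. Let $G_1,\dots,G_M$ be independent Ginibre matrices, and consider
\[
\Pi^{(t)}=X_t\cdots X_1\,G_1\cdots G_{M-t},\qquad 0\le t\le M .
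\]
Replacing the leftmost factor $X_t$ of $\Pi^{(t)}$ by an independent Ginibre matrix produces the singular value law of $\Pi^{(t-1)}$. We make each such replacement one row at a time. All intermediate products satisfy \eqref{assume} with common constants. After relabeling rows, it is therefore enough to show, for any product satisfying \eqref{assume}, that replacing $y=y_N$ by a Gaussian vector changes $\E\Phi(\mathbf S)$ by at most
\begin{equation}\label{onerow}
\frac{CN^{8\epsilon}}{MN}\cdot\frac\rho N .
\end{equation}
We condition on all other entries. At a cost $\bigO(N^{-10})$, we assume that the bound of Lemma \ref{lem:local} holds and that $\|R_{M-1}\|^2\le N^2$.

\smallskip\noindent\emph{Step 2: the effect of one row.}
Put $v=R_{M-1}^*y$, so that $R_M^*R_M=W+vv^*$. Let $f$ be one of the test functions, and let $F(\lambda)=f(\rho\log(\lambda/E))$ for $\lambda>0$ and $F(\lambda)=0$ otherwise. Then $F'$ is supported in $|\lambda-E|\le CE/\rho$, and $|F^{(j)}|\le C(j)(\rho/E)^j$. Take a large integer $n_0$ and a smooth compactly supported cutoff $\chi$ equal to $1$ near $0$. Define
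\[
g(z)=\chi\Big(\frac{\rho\Im z}E\Big)\sum_{j=0}^{n_0}F^{(j+1)}(\Re z)\frac{(i\Im z)^j}{j!},\qquad \nu(dz)=\frac1\pi\,\bar\partial g(z)\,d^2z .
\]
For suitable $C_1$, the measure $\nu$ is supported in $|z-E|\le C_1E/\rho$. Moreover
\begin{equation}\label{dbar}
|\bar\partial g(z)|\le C(\rho/E)^2(\rho|\Im z|/E)^{n_0},\qquad |\nu|(\mathbb C)\le C,\qquad\nu(\mathbb C)=0 .
\end{equation}
The Cauchy--Pompeiu formula gives $F'(\lambda)=\int(\lambda-z)^{-1}\nu(dz)$. Let $\lambda_j^\circ\le\lambda_j$ be the ordered eigenvalues of $W$. For nonreal $z$,
\[
\sum_j\int_{\lambda_j^\circ}^{\lambda_j}\frac{d\lambda}{\lambda-z}=\Log\big(1-v^*(z-W)^{-1}v\big)=\Log\big(1-y^*Q(z)y\big),
\]
with the principal branch. To see this, note that for $v\ne0$ the argument of $\Log$ is nonreal. Both sides are thus analytic in each half-plane, have the same exponential, and vanish at $\pm i\infty$. Consequently
\[
\Delta:=\tr F(W+vv^*)-\tr F(W)=\int\Log\big(1-y^*Q(z)y\big)\,\nu(dz).
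\]
Since $\sum_j(\lambda_j-\lambda_j^\circ)=|v|^2$, the integrand is at most $|v|^2/|\Im z|$ in modulus.

Write
\[
y^*Q(z)y=b+A+B(z),\qquad A=b(|y|^2-1),\qquad B(z)=y^*(Q(z)-bI)y .
\]
By \eqref{quad}, $\|B(z)\|_{L^p}\le C(p)\Lambda$ on $\mathcal D$, and $\|A\|_{L^p}\le C(p)M^{-1}N^{-1/2}\le C'(p)\Lambda$. When $|y|^2\le2$, the function $B$ has a Lipschitz constant on $\mathcal D$ that is polynomial in $N$. Using a net in $\mathcal D$, we conclude that with overwhelming probability
\begin{equation}\label{small}
|y|^2\le2,\qquad |A|+\sup_{\mathcal D}|B|\le N^\epsilon\Lambda\le N^{-\epsilon}.
\end{equation}
Assume \eqref{small}, and take $n_0$ large. By \eqref{dbar}, the complement of $\mathcal D$ contributes $\bigO(N^{-10})$ to $\Delta$, and $\nu(\mathcal D)=\bigO(N^{-10})$. We may therefore subtract the constant $\Log(1-b-A)$ from the integrand. As $\Re(1-b)\ge1/C$, this gives
\begin{equation}\label{Delta}
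\Delta=\int_{\mathcal D}\Log\Big(1-\frac{B(z)}{1-b-A}\Big)\nu(dz)+\bigO(N^{-10}).
\end{equation}

Apply \eqref{Delta} to each test function. Let $\mathbf S^\circ$ be the vector $\mathbf S$ computed from $W$. Expand $\Phi$ about $\mathbf S^\circ$, and expand the logarithms in powers of $A$ and $B(z)$, up to a fixed total degree larger than $10/\epsilon$. On the event \eqref{small} we obtain
\begin{equation}\label{taylor}
\Phi(\mathbf S)=\Phi(\mathbf S^\circ)+\sum_{p\ge0,\ n\ge1}\int_{\mathcal D^n}A^pB(z_1)\cdots B(z_n)\,\nu_{p,n}(dz_1\cdots dz_n)+\bigO(N^{-10}).
\end{equation}
The sum is finite. The complex measures $\nu_{p,n}$ have bounded total variation, and they depend neither on $y$ nor on its law. Both $\Phi(\mathbf S)$ and the sum are bounded in $L^2$. Hence \eqref{taylor} holds in expectation over $y$, without the restriction \eqref{small}.

\smallskip\noindent\emph{Step 3: comparison of moments.}
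Let $A_1,\dots,A_r$ be deterministic matrices, and expand $\E\prod_{i\le r}y^*A_iy$ as a sum over $2r$ indices. Terms in which some index value occurs exactly once vanish. Terms in which each value occurs exactly twice are determined by the second moments. The other terms involve at most $r-1$ distinct values, and each is at most $CN^{-r}\prod_i\|A_i\|_{\max}$. So replacing $y$ by a Gaussian vector changes the expectation by at most
\[
CN^{-1}\prod_{i\le r}\|A_i\|_{\max},
\]
and does not change it if $r=1$.

Expand $A^p=b^p(y^*Iy-1)^p$ binomially. It follows that the $(p,n)$ term of \eqref{taylor} changes in mean by at most $C|b|^p\Lambda^n/N$, and that the $(0,1)$ term does not change. The total change is at most $C\Lambda(\Lambda+|b|)/N+\bigO(N^{-10})$. Since $\Lambda+|b|\le CN^{4\epsilon}/M$, this proves \eqref{onerow}, and with it the theorem. \qed

\subsubsection{Proof of Lemma \ref{lem:crude}}\label{sec:crude}

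We claim that for fixed $k$ and $t\le C_0N$,
\begin{equation}\label{moments}
\E\tr(R_t^*R_t)^k\le C(k)N(t+1)^{k-1},\qquad \E(\tr R_t^*R_t)^k\le C(k)N^k .
\end{equation}
The first bound gives $\Prob(\|R_t\|^2>N^\sigma M)\le CN^{1-\sigma k}$. If $y^*$ is row $j$ of $Y_t$, then $(R_tR_t^*)_{jj}=y^*R_{t-1}R_{t-1}^*y$. By \eqref{quad} and the second bound, this is bounded in every $L^p$. So the lemma follows from \eqref{moments}.

Expand either moment as a sum over index vectors $i^{(0)},\dots,i^{(t)}\in\{1,\dots,N\}^{2k}$. The factor $Y_s$ contributes $2k$ entries or their conjugates, at the positions $(i^{(s)}_a,i^{(s-1)}_a)$, $a\le2k$. The traces force $i^{(0)}$ and $i^{(t)}$ to be constant on the blocks of two fixed pairings $\pi_0$ and $\pi_{t+1}$ of $\{1,\dots,2k\}$. Write $|\pi|$ for the number of blocks and $\vee$ for the join. Then $d:=k-|\pi_0\vee\pi_{t+1}|$ equals $k-1$ for the first moment and $0$ for the second.

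For $1\le s\le t$, let $\pi_s$ be the partition recording which of the $2k$ positions in $Y_s$ coincide. The expectation over $Y_s$ vanishes if $\pi_s$ has a singleton. Its modulus is at most $N^{-k}$ if $\pi_s$ is a pairing, and at most $CN^{-k}$ otherwise. The vector $i^{(s)}$ is constant on the blocks of $\pi_s\vee\pi_{s+1}$. With $d_s=k-|\pi_s\vee\pi_{s+1}|\ge0$, the moment is therefore at most
\[
N^k\sum_{\pi_1,\dots,\pi_t}C^{\#\{s:\ \pi_s\text{ is not a pairing}\}}\,N^{-(d_0+\dots+d_t)},
\]
where the sum is over partitions without singletons.

If $d_s=0$, then $\pi_s=\pi_{s+1}$ is a pairing. So at most $\binom{t+1}rC^r$ sequences have exactly $r$ nonzero $d_s$, and each of them contains at most $r$ non-pairings. Next, $\pi_s\vee\pi_{s+1}$ arises from $\pi_s$ by at most $d_s$ mergers of blocks. Hence joining $\pi_{s+1}$ to $\pi_0\vee\dots\vee\pi_s$ lowers the number of blocks by at most $d_s$, which gives $\sum_sd_s\ge d$. The moment is thus at most
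\[
N^k\sum_{r\ge0}\frac{(C(t+1))^r}{r!}N^{-\max(r,d)}\le C'N^k\Big(\frac{t+1}N\Big)^d .
\]
This is \eqref{moments}. \qed

\subsubsection{Proof of Lemma \ref{lem:local}}\label{sec:local}

Put $\Theta=N^\epsilon$. If $N/M\le\Theta^2$, take $b=0$. By Lemma \ref{lem:crude}, with overwhelming probability, on $\mathcal D$,
\[
\|Q(z)\|_{\max}\le\frac{\max_j(R_{M-1}R_{M-1}^*)_{jj}}{|\Im z|}\le\frac{C\Theta^{3/2}\rho}M\le\Lambda .
\]
From now on $N/M>\Theta^2$. We estimate $Q$ at one random point $z_M$ near $E$, the endpoint of a sequence $z_0,\dots,z_M$ built one factor at a time. The estimate is extended to $\mathcal D$ in the last step.

\smallskip\noindent\emph{Step 1: the deterministic characteristic.}
Define
\begin{align*}
a&=\Theta M/N,&\mu&=(1-a)\frac{\sin\varphi}{\sin (M\varphi)}e^{-i\theta},&\eta&=a&&\text{if }\theta>0,\\
a&=(\Theta M/N)^{1/3},&\mu&=\frac{1-a-ia}M,&\eta&=a^2&&\text{if }\theta=0 .
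\end{align*}
In both cases $a\le\Theta^{-1/3}$. For $0\le t\le M$ put
\[
h=-\Im\mu>0,\qquad b=\frac\mu{1+\mu},\qquad\omega_t=\frac{(1+\mu)^{t+1}}\mu,\qquad\eta_t=\eta+(M-t)h .
\]
We claim that
\begin{gather}
|\mu|\asymp M^{-1},\quad\Re(1+\mu)\ge1/C,\quad Nh\eta\asymp\Theta,\quad h\le C\Theta\rho/N,\quad 1/C\le\eta\rho\le C\Theta,\label{par1}\\
|\omega_t|\asymp M,\qquad\Im\omega_t\asymp M\eta_t,\qquad|\omega_M-E|\le CM\eta.\label{par2}
\end{gather}
For $\theta>0$ and $a=0$ one has $1+\mu=e^{-i\varphi}\sin\theta/\sin(M\varphi)$, where $\varphi\le\theta/2<\pi/2$, and $\omega_M=E$. With this identity, \eqref{par1} and $|\omega_t|\asymp M$ follow from the definitions. In particular $b$ has the required properties.

Define $\log\omega_t=(t+1)\Log(1+\mu)-\Log\mu$. For $\theta>0$, the derivative of $\log\omega_M$ in $a$ is bounded, and its imaginary part is $(M+1)h/((1-a)|1+\mu|^2)\asymp1$. For $\theta=0$, with $u=-(1+i)a$,
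\[
\log\frac{\omega_M}E=(M+1)\Log\Big(1+\frac u{M+1}\Big)-\Log(1+u)=\frac{iMa^2}{M+1}+\bigO(a^3).
\]
In both cases $\log(\omega_M/E)=\bigO(\eta)$ and $\arg\omega_M\asymp\eta$. Finally, $\arg\omega_t=\arg\omega_M+(M-t)|\arg(1+\mu)|\asymp\eta_t$. This angle is at most $|\arg\mu|$, which stays away from $\pi$. This proves \eqref{par2}.

Let $L=\Theta^{1/20}$ and $\epsilon_N=L^5/\Theta$. For $1\le t\le M$ and $0\le s\le N$ put
\[
\eta_{t,s}=\frac{\eta_t}L+h\Big(1-\frac sN\Big),\qquad w_{t,s}=\frac h{N\eta_{t,s}} .
\]
Then
\begin{equation}\label{w1}
\frac1{N\eta_{t,s}}\le\frac{CLh}\Theta,\qquad w_{t,s}\le\frac{CLh^2}\Theta,\qquad 1+w_{t,s}=\frac{\eta_{t,s-1}}{\eta_{t,s}}\quad(s\ge1).
\end{equation}
Hence $\sum_{s=1}^Nw_{t,s}\le2\log(1+Lh/\eta_t)$. Using $\eta_t\ge(M-t)h$, we obtain
\begin{equation}\label{w2}
\sum_{s=1}^Nw_{t,s}\le C\log N,\qquad\sum_{t=1}^M\sum_{s=1}^Nw_{t,s}\le CL\log N,\qquad\sum_{t=0}^{M-1}\frac1{N\eta_t}\le\frac{C\eta\log N}\Theta .
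\end{equation}

\smallskip\noindent\emph{Step 2: the random characteristic.}
Set $z_0=\omega_0$. As long as $\Im z_t>0$, define
\[
m_t=z_t\tr(z_t-R_t^*R_t)^{-1}-N,\qquad c_{t+1}=1+\frac{m_t}N,\qquad z_{t+1}=c_{t+1}z_t .
\]
Then $m_0=N\mu$, and $c_t,z_t$ depend only on $Y_1,\dots,Y_{t-1}$.

When $t$ is fixed we write $R=R_{t-1}$, $z=z_t$, $c=c_t$ and $w_s=w_{t,s}$, and we let $y_1^*,\dots,y_N^*$ be the rows of $Y_t$. For $0\le s\le N$ put
\[
T_s=\sum_{i\le s}y_iy_i^*+c\Big(1-\frac sN\Big)I,\quad G_s=(z-R^*T_sR)^{-1},\quad Q_s=RG_sR^*,\quad b_s=\frac{\tr Q_s}N .
\]
We write $Q_{t,s}$ and $b_{t,s}$ when $t$ must be shown. Since $G_0=c^{-1}(z_{t-1}-R^*R)^{-1}$,
\begin{equation}\label{ends}
z\tr G_0=N+m_{t-1},\qquad z\tr G_N=N+m_t,\qquad b_0=1-1/c .
\end{equation}
We shall prove by induction that, with overwhelming probability, for all $t$ and $s$,
\begin{gather}
|m_t-N\mu|\le L^5/\eta_t,\tag{$\mathrm A_t$}\\
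N|b_{t,s}-b_{t,0}|\le L^3/\eta_{t,s}\qquad\text{and}\qquad\|Q_{t,s}-b_{t,0}I\|_{\max}\le h.\tag{$\mathrm B_{t,s}$}
\end{gather}
For $1\le s\le N$, let $\mathcal G_{t,s}$ be the event that $\|R_{t-1}\|^2\le L^{1/2}M$, that $(\mathrm A_{t'})$ holds for all $t'<t$, and that $(\mathrm B_{t,s-1})$ holds. Order the rows lexicographically by $(t,s)$. Then $\mathcal G_{t,s}$ is determined by the rows before row $s$ of $Y_t$.

Suppose $(\mathrm A_{t'})$ holds for all $t'<t$. Since $z_t=z_0c_1\cdots c_t$, we get from \eqref{par1}, \eqref{par2} and \eqref{w2} that
\begin{equation}\label{cz}
c_t=1+\mu+\bigO(\epsilon_Nh),\qquad z_t=\omega_t\big(1+\bigO(\epsilon_N\eta\log N)\big),\qquad|z_t|\asymp M,\qquad\Im z_t\asymp M\eta_t .
\end{equation}
In particular $\Im z>0$ and $\Im c<0$. So $z-R^*T_sR$ has positive definite imaginary part, and all the inverses above exist.

\smallskip\noindent\emph{Step 3: Ward inequalities.}
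Assume \eqref{cz} and $\|R\|^2\le L^{1/2}M$. Let $T$ be any matrix with $\Im T=-\tau I$, where $\tau=|\Im c|(1-s/N)$. Put $G=(z-R^*TR)^{-1}$ and $Q=RGR^*$. The resolvent identity gives
\begin{equation}\label{ward1}
-\Im Q=\Im z\,(GR^*)^*(GR^*)+\tau Q^*Q=\Im z\,(RG)(RG)^*+\tau QQ^* .
\end{equation}
We have $\Im z\ge\|R\|^2\eta_t/L$ and $|\Im c|\ge(1-C\epsilon_N)h$. Hence both $Q^*Q$ and $QQ^*$ are at most $(1+C\epsilon_N)\eta_{t,s}^{-1}(-\Im Q)$. With $\mathbf e_j$ the coordinate vectors, this yields
\begin{equation}\label{ward2}
\|Q\|\le\frac2{\eta_{t,s}},\qquad\|Q\|_{\HS}^2\le(1+C\epsilon_N)\frac{|\Im\tr Q|}{\eta_{t,s}},\qquad|Q\mathbf e_j|^2,\ |Q^*\mathbf e_j|^2\le\frac{2|\Im Q_{jj}|}{\eta_{t,s}} .
\end{equation}

\smallskip\noindent\emph{Step 4: adding one row.}
Work on $\mathcal G_{t,s}$. Define $G',Q',b'$ as in Step 2, but from the matrix
\[
T'=T_{s-1}-\frac cNI=T_s-y_sy_s^*.
\]
They do not involve $y=y_s$. By \eqref{ends} and \eqref{cz}, $|\Im b_0|=(1+\bigO(\epsilon_N))h/|c|^2$. So the diagonal entries of $Q_{s-1}$ have imaginary parts $\bigO(h)$. Also $\|Q_{s-1}\|=o(N)$ by \eqref{ward2} and \eqref{w1}. The resolvent identity gives
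\[
Q'-Q_{s-1}=-\frac cNQ_{s-1}\Big(I+\frac cNQ_{s-1}\Big)^{-1}Q_{s-1},
\]
and therefore $\|Q'-Q_{s-1}\|_{\max}\le Cw_s$ by \eqref{ward2}. Consequently $|\Im Q'_{jj}|\le Ch$ and $|\Im b'|=(1+\bigO(\epsilon_N))h/|c|^2$. With $c'=1/(1-b')$, we obtain
\begin{equation}\label{prime}
|b'-b_{s-1}|\le Cw_s,\qquad c'-c=cc'(b'-b_0)=\bigO\Big(\frac{L^3}{N\eta_{t,s}}\Big),\qquad\|Q'\|_{\HS}^2\le(1+C\epsilon_N)\frac{N^2w_s}{|c|^2}.
\end{equation}

We follow $\tr JG_s$ for three kinds of matrices $J$. Each comes with a deterministic scale $D$, and we put $K=RG'JG'R^*$:
\[
\begin{array}{c|c|c|c|c}
&J&\tr JG_s&K&D\\ \hline
\text{(a)}&R^*R&Nb_s&(Q')^2&1/\eta_{t,s}\\
\text{(b)}&zI&z\tr G_s&z(RG')(G'R^*)&1/\eta_t\\
\text{(c)}&R^*\mathbf e_l\mathbf e_j^*R&(Q_s)_{jl}&Q'\mathbf e_l\mathbf e_j^*Q'&h\sqrt{L/\Theta}
\end{array}
\]
In all three cases
\begin{equation}\label{Kbound}
\|K\|_{\HS}\le CND\sqrt{w_s},\qquad|\tr K|\le CNhD .
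\end{equation}
In case (a), use $\|K\|_{\HS}\le\|Q'\|\|Q'\|_{\HS}$ and $|\tr K|\le\|Q'\|_{\HS}^2$. In case (b), \eqref{ward1} gives
\[
\Im z\,\|RG'\|^2\le2/\eta_{t,s},\qquad \Im z\,\big(\|RG'\|_{\HS}^2+\|G'R^*\|_{\HS}^2\big)\le CNh,
\]
and $|z|/\Im z\le C/\eta_t$. In case (c), both quantities are at most $|Q'\mathbf e_l|\,|Q'^*\mathbf e_j|\le CNw_s$, and we use \eqref{w1}.

Expand $G_s$ about $G'$ by the Sherman--Morrison formula, and $G_{s-1}$ about $G'$ by two applications of the resolvent identity. This gives the exact formula
\begin{equation}\label{exact}
\tr J(G_s-G_{s-1})=\frac{y^*Ky}{1-y^*Q'y}-\frac cN\tr K-\frac{c^2}{N^2}\tr(Q_{s-1}K).
\end{equation}
Put $Z_K=y^*Ky-N^{-1}\tr K$ and $Z_Q=y^*Q'y-b'$, and define
\[
d_{t,s}=\mathbf 1_{\mathcal G_{t,s}}\Big(c'Z_K+(c')^2Z_Q\frac{\tr K}N\Big).
\]
For each kind of $J$, with $j,l$ fixed in case (c), these are martingale differences. By \eqref{quad}, \eqref{prime} and \eqref{Kbound}, $\|d_{t,s}\|_{L^p}\le C(p)D\sqrt{w_{t,s}}$.

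For a set $S$ of one or two row indices, let $Y_S$ consist of those rows of $Y_t$. Let $Q^S$ be defined like $Q_N$ with those rows omitted, so that it is independent of $Y_S$. By Lemma \ref{lem:crude}, \eqref{quad}, \eqref{burk} and Markov's inequality, the following hold simultaneously with overwhelming probability.
\begin{enumerate}
\item[(i)] $\|R_t\|^2\le L^{1/2}M$ for all $t$.
\item[(ii)] Whenever $\mathcal G_{t,s}$ occurs, $|Z_Q|\le L\sqrt{w_{t,s}}$, and $|Z_K|\le LD\sqrt{w_{t,s}}$ for each $J$.
\item[(iii)] For each kind of $J$ and each interval of consecutive pairs $(t,s)$, the sums over that interval satisfy $|\sum d_{t,s}|\le L(\sum D^2w_{t,s})^{1/2}$.
\item[(iv)] Whenever $\Im z_t>0$, we have $\|Y_SQ^SY_S^*-N^{-1}(\tr Q^S)I\|_{\max}\le L\|Q^S\|_{\HS}/N$ for all $S$.
\end{enumerate}
We assume (i)--(iv) from now on. The rest of the proof is deterministic.

On $\mathcal G_{t,s}$ we have $Z_Q=o(1)$, so $(1-y^*Q'y)^{-1}=c'+(c')^2Z_Q+\bigO(|Z_Q|^2)$. The last term of \eqref{exact} is $\bigO(Dw_s)$, because $\|Q_{s-1}\|_{\HS}\le CN\sqrt{w_s}$. Hence
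\begin{align}
\tr J(G_s-G_{s-1})&=d_{t,s}+(c'-c)\frac{\tr K}N+\bigO(L^2Dw_s)\label{inc1}\\
&=d_{t,s}+\bigO(L^3Dw_s),\label{inc2}
\end{align}
where the second line uses \eqref{prime} and \eqref{Kbound}.

\smallskip\noindent\emph{Step 5: the induction.}
Statements $(\mathrm A_0)$ and $(\mathrm B_{1,0})$ hold because $m_0=N\mu$ and $Q_{1,0}=b_{1,0}I$. So $\mathcal G_{1,1}$ occurs. Suppose that all the events up to and including $\mathcal G_{t,s}$ occur. We prove $(\mathrm B_{t,s})$ and, if $s=N$ and $t<M$, also $(\mathrm A_t)$ and $(\mathrm B_{t+1,0})$. This shows that the next event occurs.

\emph{The first bound in $(\mathrm B_{t,s})$.} Put $u_r=N(b_r-b_0)$. For $r\le s$, \eqref{inc1} in case (a) and \eqref{prime} give
\[
u_r-u_{r-1}=a_ru_{r-1}+d_{t,r}+\bigO\Big(\frac{L^2w_r}{\eta_{t,r}}\Big),\qquad a_r=\frac{cc'\tr(Q')^2}{N^2},\qquad|a_r|\le(1+C\epsilon_N)w_r ,
\]
where $c'$ and $Q'$ refer to step $r$. Let $v_r=\sum_{i\le r}|a_i||u_{i-1}|$. As $\eta_{t,r}$ decreases in $r$, (iii) and \eqref{w2} give $|u_r|\le v_r+\Gamma/\eta_{t,r}$ with $\Gamma=CL^2\log N$. Thus
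\[
v_r\le(1+|a_r|)v_{r-1}+|a_r|\Gamma/\eta_{t,r-1}.
\]
Multiply by $\eta_{t,r}$ and use the identity in \eqref{w1}. Since the constant in the bound for $a_r$ is $1+C\epsilon_N$, we get
\[
\eta_{t,r}v_r\le(1+C\epsilon_Nw_r)\,\eta_{t,r-1}v_{r-1}+2\Gamma w_r .
\]
Iterating and using \eqref{w2}, we find $\eta_{t,s}v_s\le C\Gamma\log N$. So $\eta_{t,s}|u_s|\le CL^2\log^2N\le L^3$.

\emph{The second bound in $(\mathrm B_{t,s})$.} Sum \eqref{inc2} in case (c) over the steps $(t,1),\dots,(t,s)$. By (iii) and \eqref{w2},
\[
\|Q_s-Q_0\|_{\max}\le CL^3h\sqrt{L/\Theta}\,\log N\le h/2 .
\]
It remains to know that
\begin{equation}\label{start}
\|Q_{t,0}-b_{t,0}I\|_{\max}\le h/2 .
\end{equation}
This is clear for $t=1$. For later factors it is proved below, at the end of the preceding factor.

\emph{The bound $(\mathrm A_t)$ when $s=N$.} Sum \eqref{inc2} in case (b) over all steps up to $(t,N)$. By \eqref{ends} the sum telescopes to $m_t-m_0$. Since $\eta_{t'}\ge\eta_t$ for $t'\le t$, (iii) and \eqref{w2} give
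\[
|m_t-N\mu|\le CL^4\log N/\eta_t\le L^5/\eta_t.
\]

\emph{The bound \eqref{start} for $t+1$ when $s=N$.} By definition $Q_{t+1,0}=c_{t+1}^{-1}Y_tQ_NY_t^*$. For $S$ as in (iv), the Woodbury identity gives
\[
I+Y_SQ_NY_S^*=(I-Y_SQ^SY_S^*)^{-1}.
\]
The matrices $Q^S$ and $Q_N$ differ by rank at most $2$, and both satisfy \eqref{ward2} with $s=N$. So their traces differ by at most $8/\eta_{t,N}$. By $(\mathrm B_{t,N})$ and \eqref{w1}, $N^{-1}\tr Q^S=b_0+o(h)$. Then \eqref{ward2} gives $L\|Q^S\|_{\HS}/N\le CL\sqrt{w_N}=o(h)$. By (iv), $Y_SQ^SY_S^*=b_0I+o(h)$, and so $Y_SQ_NY_S^*=(c_t-1)I+o(h)$.

Every entry of $Y_tQ_NY_t^*$ lies in one such block. Also $c_{t+1}=c_t+o(h)$ by \eqref{cz}. Hence $\|Q_{t+1,0}-(1-1/c_{t+1})I\|_{\max}=o(h)$, uniformly in $t$. This is \eqref{start} for $t+1$, and it implies $(\mathrm B_{t+1,0})$. The induction is complete.

\smallskip\noindent\emph{Step 6: from $z_M$ to $\mathcal D$.}
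At the last step $(M,N)$, the matrix $Q'$ equals $Q(\zeta)$ with $\zeta=z_M$. By Step 4, \eqref{par2} and \eqref{cz},
\[
\|Q(\zeta)-bI\|_{\max}\le Ch,\qquad|\Im Q(\zeta)_{jj}|\le Ch,\qquad|\zeta-E|\le CM\eta,\qquad\Im\zeta\asymp M\eta .
\]
For $z\in\mathcal D$, \eqref{par1} gives $|z-\zeta|\le C\Im\zeta$ and $|z-\zeta|\le C\Theta^2|\Im z|$. For every real $\lambda$ we therefore have $|\zeta-\lambda|\le C\Theta^2|z-\lambda|$, and
\[
\Big|\frac1{z-\lambda}-\frac1{\zeta-\lambda}\Big|\le C\Theta^2\frac{\Im\zeta}{|\zeta-\lambda|^2}.
\]
Insert the spectral decomposition of $W$ and apply the Cauchy--Schwarz inequality:
\[
|Q(z)_{jl}-Q(\zeta)_{jl}|\le C\Theta^2\,|\Im Q(\zeta)_{jj}|^{1/2}|\Im Q(\zeta)_{ll}|^{1/2}\le C\Theta^2h .
\]
Hence $\|Q(z)-bI\|_{\max}\le C\Theta^2h\le C\Theta^3\rho/N\le\Lambda$. \qed

\section{Further discussion}\label{sec:disc}

\subsection{The centering in case I}

For $\beta=2$, the first term of \eqref{centering} is $(M+1)\psi(N-j+1)$, the centering in \cite[Theorem 1.1]{LWW}. Measured in standard deviations, the second term is
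\[
-\kappa\Big(j+\frac12\Big)\sqrt{M/N^3}.
\]
So for fixed $\kappa\ne0$, within the range of Theorem \ref{thm:I}, the Ginibre statement holds exactly when $M=o(N^3)$. For example, entries uniform on the unit circle have $\kappa=-1$. With $M=N^3$ and the Ginibre normalization, $\xi_1$ then converges to a Gaussian with mean $3/2$.

Under \eqref{assume} alone, some upper bound on $M$ is needed whatever the centering. If the entries have an atom at $0$, then $\Pi_M=0$ with high probability once $M\ge e^{CN^2}$.

\subsection{Open questions}

\begin{que}
Prove part (2) of Theorem \ref{thm:III} when $M\to\infty$ more slowly than every power of $N$. It would suffice to remove the factor $N^\epsilon$ from Theorem \ref{thm:comp}.
\end{que}

\begin{que}
Show that real Ginibre products have GOE statistics in case III. By Theorem \ref{thm:comp} this would give the real analogue of Theorem \ref{thm:III}. For $\beta=1$, find also a closed formula for the law of $\alpha_1$ in Theorem \ref{thm:II}.
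\end{que}

\begin{que}
Determine, as a function of the growth of $M$, the weakest tail condition on the entries under which the largest singular value is universal.
\end{que}

\end{document}
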